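\documentclass[11pt,a4paper,leqno]{amsart}

\usepackage{fullpage,amsmath,amsthm,amsfonts,amssymb}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\Ker}{{\rm Ker}}
\newcommand{\Jac}{{\rm Jac}}
\newcommand{\Pic}{{\rm Pic}}
\newcommand{\MW}{{\rm MW}}
\newcommand{\Mod}{{\rm Mod}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\Sp}{{\rm Sp}}
\newcommand{\cl}{{\rm cl}}
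\newcommand{\pr}{{\rm pr}}
\newcommand{\Imag}{{\rm Im}\,}
\newcommand{\ol}{\overline}
\newcommand{\ddb}{i\partial\bar\partial}

\newtheorem{Defi}{Definition}[section]
\newtheorem{Prop}[Defi]{Proposition}
\newtheorem{Lemma}[Defi]{Lemma}
\newtheorem{Cor}[Defi]{Corollary}
\newtheorem{Thm}[Defi]{Theorem}

\begin{document}
\title{Continuous sections and the Mordell-Weil group
over an orbit closure of translation surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Jacobians over an orbit closure of translation surfaces have a
factor $A$ with real multiplication. Suppose that $A$ has at least two
moduli, which is automatic in rank at least two. We prove that over
any finite unramified cover every continuous section of $A$ is
homotopic to a unique algebraic one, and that the zeros of the one-form
generate these sections up to finite index. If $A$ has only one
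modulus this is false, and we compute the defect.
\newline
As an application we determine the first cohomology, with coefficients
in the homology of the surface, of every subgroup of finite index in a
mapping class group of genus at least two.
\end{abstract}
\maketitle

\section*{Introduction}
A translation surface is a compact Riemann surface with a non-zero
holomorphic one-form $\omega$. The closure $\cM$ of its
$\GL_2^+(\RR)$-orbit in a stratum is an algebraic variety that is linear
in period coordinates (\cite{EMM15}, \cite{Fi16a}). One writes
$\dim \cM = 2p+d$, where $p$ is the {\em rank} and $d$, the {\em rel},
counts the deformations that fix the absolute periods. Let $B$ be a
finite unramified cover of $\cM/\CC^*$, high enough to carry the usual
universal objects. The Jacobians over $B$ have a factor $A/B$ that
carries $\omega$. It has real multiplication by an order $\cO$ in a field $K$
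of degree $r$, and its dimension is $rp$.
\par
For a closed orbit, i.e.\ over a Teichm\"uller curve, M\"oller proved in
\cite{Mo06b} that the group $\MW(A/B)$ of algebraic sections is finite.
He deduced that the difference of two periodic points of a Veech surface
is torsion in $A$. Filip (\cite{Fi16a}) extended the torsion statement
to all orbit closures: an $\cO$-linear combination of differences of
zeros is torsion as soon as its period is determined on $\cM$ by the absolute
periods.
\par
Both results concern algebraic sections. We determine all sections of
$A/B$ up to finite index, and we show that, apart from one degenerate case,
it is enough for them to be continuous. Let $m$ be the number of moduli of
the family $A/B$. We will see that $m \geq 2$ whenever $p \geq 2$.
\par
{\bf Theorem \ref{main}:} {\em Suppose that $m \geq 2$. Then every
continuous section of $A/B$ is homotopic to exactly one algebraic
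section. The group $\MW(A/B)$ has rank $rd$, and the differences of the
zeros of $\omega$ generate an $\cO$-submodule of finite index.}
\par
In particular, if $p \geq 2$ and $d=0$, the difference of any two
{\em continuous} sections of the family of curves is homotopic in $A$
to a torsion section. The hypothesis on $m$ cannot be weakened:
\par
{\bf Theorem \ref{onemod}:} {\em Suppose that $m=1$, so that $A$ comes
from a curve $C$. The description of $\MW(A/B)$ remains true, but the
homotopy classes of continuous sections form a group of the larger rank
$rd + 2r|\chi(C)|$.}
\par
These theorems compute the first cohomology of $\pi_1(B)$ with
coefficients in $H_1(A,\QQ)$. The cover $B$ is arbitrary, so no knowledge
of generators of this group can be used. Applied to the principal
stratum the first theorem gives:
\par
{\bf Theorem \ref{mcg}:} {\em Let $g \geq 2$ and let $\Gamma$ be any
subgroup of finite index in the pure mapping class group $\Mod_{g,n}$.
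Then $H^1(\Gamma, H^1(S_g,\QQ))$ has dimension $n$.}
\par
For $g \geq 3$ and subgroups that contain the Torelli group this is due
to Hain (\cite{Ha95}), who used it to prove the Franchetta conjecture
with level structure. Note that with trivial coefficients there is no
such vanishing in genus two (\cite{McC01}).
\par
Finally we sharpen M\"oller's torsion theorem on Veech surfaces
themselves. It was known that a periodic point lies at rational height
in any cylinder that contains it (see \cite{GHS03}, \cite{Ap20}).
\par
{\bf Theorem \ref{cyl}:} {\em On a Veech surface with $r>1$ all periodic
points in the interior of a cylinder lie on one closed geodesic. Their
differences are rational multiples of this geodesic.}
\par
{\bf Contents.} \newline
Section \ref{dict} translates sections into classes in a cohomology group
with a mixed Hodge structure, as in \cite{Mo06b}. We then treat the
Hodge types separately.
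\newline
In Section \ref{moduli} we show that $m>p$ unless $m=1$. In Section
\ref{holo} we deduce that the step $F^2$ of the Hodge filtration vanishes.
This has no counterpart over a Teichm\"uller curve, where $F^2$ contains
the modular forms of weight three. The method is inspired by the differential
approach to Ax-Schanuel theorems in \cite{BCFN}. For $p=1$ the
dichotomy is in the spirit of \cite{CS08}.
\newline
In Section \ref{oneone} we show that classes of type $(1,1)$ come from
the zeros. As in \cite{Fi16a} and \cite{Fi16b} we compare growth rates along
Teichm\"uller discs. The last three sections contain the theorems stated
above.
\par
{\bf Some notation.} \newline
Varieties are complex and homotopies are taken through sections. We write
$Q(\alpha,\beta) = \int \alpha \wedge \beta$ for the intersection form
and $\|\cdot\|$ for the Hodge norm. Marked regular points are allowed and
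are counted among the zeros.

\section{A dictionary} \label{dict}

{\bf Orbit closures.} \newline
Let $B$ be a connected finite unramified cover, in the orbifold sense, of
the normalisation of $\cM/\CC^*$. We assume that $B$ is a manifold
with a universal curve $f: X \to B$, and that the zeros are sections
$Z_1,\ldots,Z_k$ of $f$, where $k \geq 1$. Let $M \to B$ be the
$\CC^*$-bundle of the one-forms $\omega$ and let $\VV = R^1f_*\QQ$. We use
the following results.
\begin{itemize}
\item[a)] (\cite{EMM15}, \cite{Fi16a}) The manifold $B$ is
quasi-projective. There is a real local system $\TT$ on $B$, contained in the
cohomology of the fibres relative to the zeros, such that the periods of
$\omega$ identify $M$ locally with $\TT_\CC$. The surfaces of area one in
$M$ carry a finite $\SL_2(\RR)$-invariant measure of full support.
\item[b)] (\cite{Wr14}, \cite{Fi16b}) Let $\pr: \TT \to \LL \subset
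\VV_\RR$ be the projection onto the image of $\TT$ in absolute cohomology.
Then $\TT$ and $\LL$ are defined over a totally real field $K \subset
\RR$, and there are orthogonal decompositions of polarised variations of
Hodge structures
$$ \VV = \WW \oplus \MM, \qquad
\WW_\RR = \bigoplus_{\sigma: K \to \RR} \LL^\sigma, \qquad
\LL^{\rm id} = \LL. $$
\item[c)] (\cite{Fi17} Cor.\ 1.7) The monodromy group of $\LL$ is Zariski
dense in $\Sp(\LL)$.
\end{itemize}
The local system $\LL$ has rank $2p$. Its $(1,0)$-part $\cF$ is a bundle of
Lagrangian subspaces. The kernel $R$ of $\pr$ is a constant local system of
rank $d$. The field $K$ acts on $\WW$, and $\WW \otimes_K \RR = \LL$.
\par
Let $A \subset \Jac(X/B)$ be the abelian subscheme given by $\WW$, let
$\WW_\ZZ$ be its lattice and $\cO \subset K$ an order that acts on it. A
multiple of the orthogonal projector maps $\Jac(X/B)$ onto $A$, and in this
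way we regard $Z_i - Z_j$ as a section of $A$. We also assume that $A$ has a
level structure. It is then pulled back by a morphism $P$ from $B$ to a fine
moduli space of polarised abelian varieties. We put $m = \dim P(B)$.
\par
{\bf Sections and their classes.} \newline
As a bundle of real tori $A$ equals $\WW_\RR/\WW_\ZZ$. Hence the
connecting homomorphism $\cl$ identifies the group of homotopy classes
of continuous sections with the finitely generated group $H^1(B,\WW_\ZZ)$. Let
$$ \cZ \subset H^1(B,\WW) $$
be the $K$-span of the classes $\cl(Z_i-Z_j)$. We identify $\LL^*$ with
$\LL$ by means of $Q$. The sequence $0 \to \LL \to \TT^* \to R^* \to 0$ then
has a connecting homomorphism $\delta: R^* \to H^1(B,\LL)$.
\par
\begin{Lemma} \label{classes}
i) The map $\delta$ is injective and its image is $\cZ \otimes_K \RR$. In
particular $\dim_\QQ \cZ = rd$.
\newline
ii) The map $\cl: \MW(A/B) \to H^1(B,\WW_\ZZ)$ is injective.
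\end{Lemma}
\par
{\bf Proof:} i) A path from $Z_j$ to $Z_i$ defines a linear form on $\TT$,
and the restrictions of these forms span $R^*$. Monodromy changes the
path by closed cycles. The $\LL$-component of the resulting cocycle
represents both $\delta$ of the restricted form and, up to a constant
factor, the $\LL$-component of $\cl(Z_i-Z_j)$. This gives the image.
\newline
An element of $\Ker(\delta)$ lifts to a flat global section $\ell$ of
$\TT^*$. Evaluating $\ell$ on the periods of $\omega$ gives an
$\SL_2(\RR)$-equivariant map $M \to \CC = \RR^2$. A finite invariant measure
on $\RR^2$ is supported at the origin, so $\ell = 0$ by a).
\par
ii) Let $\cl(\nu)=0$. Represent $\nu$ by a line bundle on $X$ that is trivial
along $Z_1$. Its rational Chern class vanishes, so some power extends to
an element of $\Pic^0(\ol{X})$, where $\ol{X}$ is a smooth compactification.
The image of $\Pic^0(\ol{X})$ lies in the fixed part of $\Jac(X/B)$, and
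$H^0(B,\WW)=0$ by c). Hence $\nu$ is torsion. The torsion sections form
the group $H^0(B,\WW/\WW_\ZZ)$, which maps isomorphically onto the torsion
of $H^1(B,\WW_\ZZ)$. \hfill $\Box$
\par
{\bf Mixed Hodge structures.} \newline
For a polarised rational variation of Hodge structures of weight $n$ on $B$
the first cohomology carries a functorial mixed Hodge structure with weights
$\geq n+1$. Its Hodge filtration comes from the filtered logarithmic de Rham
complex (\cite{Sa90}, and \cite{Zu79} for curves). The summand
$\Sym^n\LL$ of $\Sym^n \WW_\RR$ is cut out by a real combination of
endomorphisms of the variation. So $H^1(B,\Sym^n\LL)$ is a real mixed Hodge
structure with weights $\geq n+1$. On an affine open subset of $B$ each
class in $F^2$ is represented by a closed algebraic one-form with values in
$F^1\Sym^n\LL$. For $n=1$ this holds on all of $B$.
\newline
A class in $H^2(X,\RR)$ of degree zero on the fibres has a {\em Leray class}
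in $H^1(B,\VV_\RR)$. This defines a surjective morphism of mixed Hodge
structures (\cite{Sa90}, \cite{Ar05}), and $W_2H^2(X)$ is the image of
$H^2(\ol{X})$ (\cite{De71}). By strictness, every real class of type $(1,1)$
in $W_2H^1(B,\VV_\RR)$ is the Leray class of a closed real $(1,1)$-form on
$\ol{X}$.
\par
{\bf Teichm\"uller discs.} \newline
Let $x \in M$ correspond to the form $\omega$. For $|t|<1$ there is a unique
complex structure for which $\omega_t = \omega + t\ol{\omega}$ is
holomorphic. This defines a holomorphic map from the unit disc to $M$, the
{\em Teichm\"uller disc} centred at $x$. In period coordinates it is
$t \mapsto x + t\ol{x}$.

\section{The number of moduli} \label{moduli}

\begin{Prop} \label{mp}
We have $m \geq p$, and $m=p$ implies $p=1$. Thus $m>p$ if and only if
$m \geq 2$.
\end{Prop}
\par
{\bf Proof:} We regard $P$ as a map on $M$. A tangent vector
$v \in \TT_\CC$ defines a symmetric form
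$\theta_v(\eta,\eta') = Q(\nabla_v\eta,\eta')$ on $\cF$, which depends only
on $dP(v)$. Since $\nabla_v\omega = \pr(v)$, we have
$$ \Ker(dP) \subset \Ker(\theta) \subset \pr^{-1}(\cF). $$
The last space has codimension $p$, so $m \geq p$.
\par
Suppose that $m=p$. Then both inclusions are equalities. Let $Y \subset M$
be a component of a general fibre of $P$. Along $Y$ the space $\cF$ with its
Hodge norm is constant, and so is the $p$-dimensional space $\Theta$ of
the forms $\theta_v$. The morphism $\omega: Y \to \cF$ is a submersion.
Its image is therefore a Zariski open set $\cF^\circ$.
\newline
Let $\omega \in \cF^\circ$ and let $v$ be tangent to the Teichm\"uller disc
at a corresponding point of $Y$. The Ahlfors-Rauch formula reads
$\theta_v(\eta,\eta) = \int (\eta/\omega)^2\, \ol{\omega}\wedge\omega$.
A meromorphic function of constant argument is constant. Hence, as in
\cite{Fo02},
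$$ |\theta_v(\eta,\eta)| \leq \|\eta\|^2, \quad
\text{with equality exactly for } \eta \in \CC\omega. \eqno(1) $$
Give $\Theta$ the norm $\sup |\theta(\eta,\eta)|/\|\eta\|^2$ and consider
the quadratic map
$$ \Psi: \cF \to \Theta^*, \qquad \Psi(\eta)(\theta) = \theta(\eta,\eta). $$
By $(1)$ the dual norm of $\Psi(\eta)$ equals $\|\eta\|^2$ on $\cF^\circ$,
hence on all of $\cF$. So $\Psi$ vanishes only at the origin, and by
B\'ezout its general fibre has $2^p$ points.
\newline
Now let $\Psi(\eta) = \Psi(\omega)$ with $\omega \in \cF^\circ$. Then
$\|\eta\| = \|\omega\|$, so $\eta$ gives equality in $(1)$. It follows that
$\eta = \pm\omega$. Thus $2^p = 2$. \hfill $\Box$
\par
We call a point of $B$ {\em very general} if it avoids a suitable countable
union of locally closed analytic subsets of smaller dimension.
\par
\begin{Lemma} \label{fixed}
Let $Y$ be a smooth connected variety and $Y \to B$ a morphism whose image
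contains a very general point. If the pullback of $\LL_\CC$ has a non-zero
flat section, then $P$ is constant on $Y$.
\end{Lemma}
\par
{\bf Proof:} Let $U$ be a proper non-zero $K$-subspace of a fibre of $\WW$.
It is a Hodge substructure on an analytic subset of the universal cover of
$B$. Suppose that this subset is everything. Then the orthogonal projector
onto $U$ is a Hodge endomorphism at every point. Monodromy acts on the space
of such endomorphisms preserving a lattice and a definite form, hence through
a finite group. This contradicts c). So at a very general point $\WW$ has no
proper non-zero $K$-stable Hodge substructure.
\newline
The invariants of $\pi_1(Y)$ in $\WW$ are non-zero and $K$-stable. By the
theorem of the fixed part (\cite{De71}) they form a constant Hodge
substructure. Hence all of $\WW$ is constant on $Y$. \hfill $\Box$

\section{Holomorphic classes} \label{holo}

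\begin{Prop} \label{F2}
If $m \geq 2$, then $F^2H^1(B,\Sym^n\LL_\CC) = 0$ for every $n \geq 1$.
\end{Prop}
\par
{\bf Proof:} We use $Q$ to view $\Sym^n\LL$ as the homogeneous polynomials
of degree $n$ on $\LL$. Then $F^1$ consists of the polynomials that vanish
on $\cF$. Let $c$ be a class in $F^2$. Over an affine open set $B^\circ$ it
is represented by a closed algebraic one-form $\alpha$ with values in $F^1$.
\par
{\em A function of the periods.}
Let $\eta$ be the tautological section on the total space of $\cF$. Its
covariant derivative $\nabla\eta$ is an algebraic map from the tangent
bundle to $\LL_\CC$. It is surjective at the points of $M \subset \cF$. Let
$E$ be a non-empty affine open subset of $\cF|_{B^\circ}$ on which
$\eta \neq 0$ and $\nabla\eta$ is surjective. The map
$\pi_1(E) \to \pi_1(B)$ is onto, so it suffices to show that $c$ vanishes
on $E$.
\newline
On the universal cover $\widetilde{E}$ we regard $\LL_\CC$ as a fixed vector
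space and $\eta: \widetilde{E} \to \LL_\CC$ as a submersion. Let $s$ be a
primitive of $\alpha$. At each point $s$ is a polynomial, whose $j$-th
derivative we denote by $s^{(j)}$. Put $\Phi = s(\eta)$. The values of
$\alpha$ vanish at $\eta$, hence
$$ d\Phi = s^{(1)}(\eta)\cdot d\eta. \eqno(2) $$
So locally $\Phi = \varphi\circ\eta$, where $\varphi$ is holomorphic on an
open subset of $\LL_\CC$. A deck transformation $\gamma$ acts on $\eta$ by
its monodromy, and $\Phi\circ\gamma = \Phi + c_\gamma(\eta)$ for a cocycle
$(c_\gamma)$ that represents $c$.
\newline
For $j>n$ the derivatives $d^j\varphi$ therefore define sections of
$\Sym^j\LL_\CC^*$ on $E$. These are algebraic. Indeed, choose an algebraic
right inverse of $\nabla\eta$ and let $D$ be the composition of $\nabla$ with
it. The operator $D$ preserves algebraic sections, and
$D^j\Phi = (d^j\varphi)\circ\eta$. Since $\nabla s = \alpha$ is algebraic,
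induction shows that $D^j\Phi - s^{(j)}(\eta)$ is algebraic for all $j$. For
$j>n$ we have $s^{(j)}=0$.
\par
{\em Its symmetries.}
An element $\xi \in \fsp(\LL_\CC)$ is a linear vector field on $\LL_\CC$. The
local functions $(\xi\varphi)\circ\eta$ glue to a function $\xi\Phi$ on
$\widetilde{E}$. Let $\cP$ be the space of polynomials of degree at most $n$
on $\LL_\CC$, and put
$$ \fg = \{\, \xi \in \fsp(\LL_\CC) : \ \xi\Phi = q(\eta)
\text{ for some } q \in \cP \,\}. $$
By the transformation rule for $\Phi$ this subspace is stable under
conjugation by the monodromy group. The adjoint representation is
irreducible, so c) leaves two cases.
\par
{\em First case: $\fg = \fsp(\LL_\CC)$.}
Then $\xi \mapsto \xi\Phi$ is a Lie algebra cocycle with values in $\cP$. By
Whitehead's lemma there is $q \in \cP$ such that all $\xi$ annihilate
$\Phi - q(\eta)$. The vector fields $\xi$ span the tangent space at each
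non-zero point of $\LL_\CC$. Hence $\Phi - q(\eta)$ is constant. So
$(c_\gamma)$ is the coboundary of the homogeneous part of degree $n$ of
$q$, and $c=0$.
\par
{\em Second case: $\fg = 0$.}
We show that this is impossible. Fix $z \in E$ over a very general point of
$B$, and put $\eta_0 = \eta(z)$ in a local flat frame. For $N>n$ consider near
$\eta_0$ the map
$$ J(y) = \bigl(y,\, d^{n+1}\varphi(y), \ldots, d^N\varphi(y)\bigr)
\ \in\ \LL_\CC \oplus \bigoplus_{j=n+1}^N \Sym^j\LL_\CC^*. $$
Let $O$ be the orbit of $J(\eta_0)$ under $\Sp(\LL_\CC)$. Its tangent vectors
at this point are
$$ \xi\cdot J(\eta_0) = dJ(\xi\eta_0) -
\bigl(0,\, d^{n+1}(\xi\varphi)(\eta_0), \ldots, d^N(\xi\varphi)(\eta_0)\bigr). $$
Thus $dJ(v) = \xi\cdot J(\eta_0)$ means that $v = \xi\eta_0$ and that
$d^j(\xi\varphi)(\eta_0) = 0$ for $n<j\leq N$. As $N$ grows, the latter
conditions define a decreasing sequence of subspaces of $\fsp(\LL_\CC)$. By
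analytic continuation their intersection is $\fg$. So for large $N$ they force
$\xi = 0$, and then $v=0$. For such an $N$ the point $\eta_0$ is isolated in
$J^{-1}(O)$.
\newline
The condition $J\circ\eta \in O$ can be tested in any symplectic frame, in
particular in an algebraic one. It therefore defines a locally closed
algebraic subset of $E$. Near $z$ this subset is the fibre
$\eta^{-1}(\eta_0)$. Let $Y$ be the smooth locus of its irreducible component
through $z$. Then $\eta$ is a non-zero flat section on $Y$, and by Lemma
\ref{fixed} the map $P$ is constant on $Y$.
\newline
We have $\dim Y = \dim E - 2p = \dim B - p$. The map $Y \to B$ is an
immersion, because $\nabla\eta$ is injective on vertical vectors. So a general
fibre of $P$ has dimension at least $\dim B - p$, i.e.\ $m \leq p$. This
contradicts Prop.\ \ref{mp}. \hfill $\Box$

\section{Classes of type $(1,1)$} \label{oneone}

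In this section $m$ is arbitrary. Embed the coarse moduli space
$\ol{M}_{g,k}$ into a projective space. Choose smooth projective
compactifications such that $f$ extends to $\ol{X} \to \ol{B}$ and the moduli
map extends to $\ol{B} \to \ol{M}_{g,k}$. Let $\kappa$ be the pullback of the
Fubini-Study form to $\ol{B}$. A one-form is determined up to scale by its
divisor. Hence the moduli map is generically finite onto its image, and the
class of $\kappa$ is big.
\par
\begin{Prop} \label{linear}
Let $\beta$ be a smooth closed real $(1,1)$-form on $\ol{X}$ of degree zero on
the fibres of $f$. Then the $\LL$-component of its Leray class lies in
$\delta(R^*)$.
\end{Prop}
\par
Let $\psi$ be the smooth real function on $X$ that vanishes along $Z_1$ and
for which $\beta' = \beta + \ddb\psi$ restricts to zero on each fibre.
Contracting $\beta'$ with a lift of a tangent vector $v$ of $B$ gives a closed
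one-form on the fibre. Let $a(v)$ be its class. Then $a$ is a closed one-form
on $B$ with values in $\VV_\RR$, and it represents the Leray class. We need an
upper and a lower bound for its growth.
\par
\begin{Lemma} \label{upper}
Along any holomorphic disc in $B$ with coordinate $t$ the class
$a(\partial_t)$ is of type $(0,1)$. Along every Teichm\"uller disc whose centre
lies outside a certain divisor we have
$$ \int_{|t|<\rho} \log\frac{\rho}{|t|}\; \|a(\partial_t)\|^2 \;
i\,dt\wedge d\bar{t} \;=\; O\Bigl(\log\frac{1}{1-\rho}\Bigr)
\qquad (\rho \to 1). $$
\end{Lemma}
\par
{\bf Proof:} In local coordinates $(t,z)$ on the family over the disc write
$$ \beta' = i\,(e\,dt\wedge d\bar{t} + w\,dt\wedge d\bar{z}
+ \bar{w}\,dz\wedge d\bar{t}\,). $$
Closedness gives $\partial_z w = 0$. So $a(\partial_t)$ is represented by the
antiholomorphic form $iw\,d\bar{z}$. Squaring, we find
$f_*(\beta'^2) = -2\|a(\partial_t)\|^2\, i\,dt\wedge d\bar{t}$. On the other
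hand $f_*(\beta'^2) = f_*(\beta^2) + \ddb h$, where
$$ h = f_*(2\psi\beta + \psi\,\ddb\psi)
= f_*(i\,\partial\psi\wedge\bar\partial\psi) \geq 0. $$
\par
Choose a K\"ahler form $\vartheta$ on $\ol{X}$ with
$\vartheta\pm\beta \geq 0$. Adding the squares of these two forms gives
$-\beta^2 \leq \vartheta^2$. The direct image $T = f_*(\vartheta^2)$ is a
closed positive current on $\ol{B}$, smooth on $B$. Since $\kappa$ is big,
Kodaira's lemma and the $\partial\bar\partial$-lemma provide a constant $C_0$,
an effective $\QQ$-divisor $\Delta$, a K\"ahler form $\vartheta'$ and a
function $u$ on $\ol{B}$ with
$$ T + [\Delta] + \vartheta' = C_0\kappa + \ddb u. $$
The function $u$ is quasi-plurisubharmonic, hence bounded above. On $B$ it is
smooth outside $\Delta$. On a disc not contained in $\Delta$ we obtain
$$ 2\|a(\partial_t)\|^2\, i\,dt\wedge d\bar{t}
\;\leq\; C_0\kappa + \ddb(u-h). \eqno(3) $$
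\par
Next, a smooth hermitian metric on the orbifold $\ol{M}_{g,k}$ is bounded by a
multiple of the Teichm\"uller metric (compare \cite{Ma76}). Indeed, the
Teichm\"uller cometric is the $L^1$-norm on quadratic differentials. Local
sections of the cotangent bundle of $\ol{M}_{g,k}$ are families of quadratic
differentials with at most simple poles at the marked points. In a collar
$xy=\varepsilon$ they are $O(|x|+|y|)\,(dx/x)^2$. Their $L^1$-norms are thus
locally bounded, and the claim follows by duality and compactness. Consequently,
on a Teichm\"uller disc $\kappa$ is at most a constant times
$(1-|t|^2)^{-2}\, i\,dt\wedge d\bar{t}$.
\par
Integrate $(3)$ against $\log(\rho/|t|)$. The first term on the right
contributes $O(\log\frac{1}{1-\rho})$. By Jensen's formula the second
contributes $\pi$ times the difference between the mean of $u-h$ over
$|t|=\rho$ and its value at the centre. This is bounded above if the centre is
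not in $\Delta$. \hfill $\Box$
\par
\begin{Lemma} \label{lower}
Let $c$ be a smooth function on the unit disc such that $c + t\bar{c}$ is
holomorphic. If $c$ is not constant, there is $\varepsilon>0$ such that for
$\rho$ close to $1$
$$ \int_{|t|<\rho} \log\frac{\rho}{|t|}\,(1-|t|^2)\,|\partial_t c|^2\;
i\,dt\wedge d\bar{t} \;\geq\; \frac{\varepsilon}{1-\rho}. $$
\end{Lemma}
\par
{\bf Proof:} Write $\Phi = c + t\bar{c} = \sum \Phi_j t^j$. Then
$c = (\Phi - t\ol{\Phi})/(1-|t|^2)$. For $j \geq 1$ the component of $c$ of
angular frequency $j$ is $b_j t^j/(1-|t|^2)$, where
$b_1 = \Phi_1 - \ol{\Phi_0}$ and $b_j = \Phi_j$ for $j \geq 2$. If all $b_j$
vanish, then $c = \Phi_0$. So some $b_j$ is non-zero. The component of
$\partial_t c$ of frequency $j-1$ is
$$ b_j\, t^{j-1}\, \frac{j-(j-1)|t|^2}{(1-|t|^2)^2}. $$
By Parseval the mean of $(1-|t|^2)|\partial_t c|^2$ over a circle close to the
boundary is at least a positive constant times $(1-|t|)^{-3}$. Integration gives
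the claim. \hfill $\Box$
\par
{\bf Proof of the proposition:} Let $s$ be a real primitive of $a$ on the
universal cover of $B$. On the pullback of $M$ to this cover put
$\Phi = Q(s,\omega)$. This function is holomorphic, since
$a(\partial_{\bar{t}})$ is of type $(1,0)$ and so pairs to zero with $\omega$.
\newline
On the Teichm\"uller disc centred at $x$, with central form $\omega$, put
$c(t) = Q(s(t),\omega)$. Since $s$ is real, $\Phi = c + t\bar{c}$ on this disc.
Holomorphy of $\Phi$ gives $\partial_t\bar{c} = -\bar{t}\,\partial_t c$, hence
$$ Q(a(\partial_t),\omega_t) = \partial_t c + t\,\partial_t\bar{c}
= (1-|t|^2)\,\partial_t c. $$
As $\|\omega_t\|^2 = (1-|t|^2)\|\omega\|^2$, the Cauchy-Schwarz inequality yields
$$ (1-|t|^2)\,|\partial_t c|^2 \leq \|\omega\|^2\,\|a(\partial_t)\|^2. $$
By the two lemmas $c$ is constant if $x$ lies outside a divisor. In period
coordinates this says $\Phi(x+t\ol{x}) = \Phi(x) + t\,\ol{\Phi(x)}$. By continuity
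$d\Phi_x(\ol{x}) = \ol{\Phi(x)}$ for all $x$.
\par
We now argue as in Kontsevich's observation that invariant complex submanifolds
are linear (see \cite{Mo08}). The function $d\Phi_x(\ol{y}) - \ol{\Phi(y)}$ is
holomorphic in $(x,\ol{y})$ and vanishes for $y=x$, so it vanishes identically.
Fixing $x$ shows that $\Phi$ is linear, and then that it is real. Thus $\Phi$ is
given by a flat section $\ell$ of $\TT^*$ over the universal cover. A deck
transformation changes $s$ by a flat section $c_\gamma$, and hence it changes
$\ell$ by $Q(c_\gamma,\pr(\cdot))$. So the $\LL$-component of the cocycle
$(c_\gamma)$ represents $\delta(\ell|_R)$, up to sign. \hfill $\Box$

\section{The Mordell-Weil group} \label{MWgroup}

\begin{Thm} \label{main}
Suppose that $m \geq 2$, for instance that $p \geq 2$. Then
$$ H^1(B,\WW) = \cZ \qquad \text{and} \qquad
H^1(B,\Sym^n\LL) = 0 \quad \text{for } n \geq 2. $$
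Every continuous section of $A/B$ is homotopic to exactly one algebraic section.
The group $\MW(A/B)$ has rank $rd$, and the sections $Z_i-Z_j$ generate an
$\cO$-submodule of finite index.
\end{Thm}
\par
{\bf Proof:} By Prop.\ \ref{F2} and Hodge symmetry only types $(a,b)$ with
$a,b \leq 1$ occur in $H^1(B,\Sym^n\LL)$. The weights are at least $n+1$. So this
group vanishes for $n \geq 2$, and for $n=1$ it is pure of type $(1,1)$. In the
latter case each real class is the Leray class of a $(1,1)$-form on $\ol{X}$.
Prop.\ \ref{linear} and Lemma \ref{classes} give
$H^1(B,\LL) = \cZ\otimes_K\RR$, hence $H^1(B,\WW) = \cZ$.
\par
It remains to show that $\cl: \MW(A/B) \to H^1(B,\WW_\ZZ)$ is onto. Let $c$ be an
integral class. By the first part $Nc = \cl(\nu)$ for some $N \geq 1$ and some
$\cO$-linear combination $\nu$ of the $Z_i-Z_j$. The points $\nu'$ with
$N\nu' = \nu$ form a torsor under $A[N]$. Its class is $\cl(\nu)$ modulo $N$, so
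the torsor has a section $\nu'$. This section is algebraic, being a component of a
finite \'etale cover. Finally $c - \cl(\nu')$ is torsion, hence the class of a
torsion section. \hfill $\Box$
\par
Since $\Sym^2\LL$ is the adjoint representation, the theorem also says that the
monodromy representation $\pi_1(B) \to \Sp(\LL)$ is infinitesimally rigid, for
every cover $B$.
\par
\begin{Cor}
Let $p \geq 2$ and $d=0$. Then the difference of any two continuous sections of
$f: X \to B$ is homotopic in $A$ to a unique torsion section.
\end{Cor}
\par
Now let $m=1$, hence $p=1$. Then $P$ factors through a surjective morphism
$q: B \to C$ onto a smooth curve, with connected general fibre, and $A$ comes from
$C$. The period map of $C$ is not constant, so $\chi(C)<0$.
\par
\begin{Thm} \label{onemod}
If $m=1$, then $H^1(B,\WW) = \cZ \oplus q^*H^1(C,\WW)$, and the second summand has
dimension $2r|\chi(C)|$. The map $\cl$ identifies $\MW(A/B)\otimes\QQ$ with $\cZ$.
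\end{Thm}
\par
{\bf Proof:} The map $\pi_1(B) \to \pi_1(C)$ is onto, so $q^*$ is injective. By c)
the local system $\WW$ has cohomology on $C$ only in degree one. This gives the
dimension.
\par
Locally the line $\cF \subset \LL_\CC$ defines a submersion $\tau$ from $B$ to
$\PP^1$, which factors through $q$. Hence $q$ is a submersion with the same local
fibres. Let $\alpha$ be a closed one-form on $B$ with values in $\cF$ that represents
a class in $F^2H^1(B,\LL_\CC)$. Equation $(2)$ with $n=1$ says that a primitive of
$\alpha$ is locally $(d\varphi)\circ\eta$. So $\alpha$ vanishes on the fibres of $q$.
Being closed, it descends to the open part of $C$ over which the fibres are connected.
Pulling back by local sections of $q$ extends it to all of $C$.
\newline
The quotient $H^1(B,\LL)/q^*H^1(C,\LL)$ thus has $F^2=0$ and is pure of type $(1,1)$.
By strictness its real classes lift to real classes of type $(1,1)$ in
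$W_2H^1(B,\LL)$. Prop.\ \ref{linear} shows that the two summands span.
\par
Suppose that the class of $\nu = \sum a_i(Z_i-Z_1)$, with $a_i \in \cO$, comes from
$C$. On a general fibre $Y$ of $q$ the section $\nu$ is a morphism to a fixed abelian
variety. It is zero on rational homology in degree one, hence constant. Normalise
$\omega$ to be flat along $Y$. This lifts $Y$ to a submanifold of $M$ with tangent
space $R_\CC$, on which $\sum a_i\int_{Z_1}^{Z_i}\omega$ is locally constant. So this
linear form vanishes on $R$, and the class of $\nu$ is zero. The sum is therefore
direct.
\par
An algebraic section is given by a line bundle on $X$, which extends to $\ol{X}$.
Its class is the Leray class of a Chern form and lies in $\cZ$ by Prop.\
\ref{linear}. \hfill $\Box$
\par
For a Teichm\"uller curve $\cZ = 0$, and the last statement is the finiteness theorem
of \cite{Mo06b}.
\par
{\bf Examples:} i) The eigenform loci of non-square discriminant in
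$\Omega M_2(1,1)$ have $p=1$, $d=1$ and $r=2$. They dominate Hilbert modular surfaces,
so $m=2$. Over any $B$ each continuous section of the Jacobian has a multiple that is
homotopic to an element of $\cO\cdot(Z_1-Z_2)$.
\newline
ii) We have $m=1$ for closed orbits and for loci of covers of tori or of Veech
surfaces. We do not know whether there are other orbit closures with $m=1$.

\section{Strata and mapping class groups} \label{strata}

A component of a stratum with $k$ zeros has $K=\QQ$, $p=g$ and $d=k-1$, and $A$ is the
whole Jacobian. By Lemma \ref{classes} the space $\cZ$ consists of the rational
divisors of degree zero supported on the zeros. Hence:
\par
\begin{Cor}
Let $B$ cover a component of a stratum with $k$ zeros in genus $g \geq 2$. Then
$H^1(B,\VV)$ has dimension $k-1$, and every continuous section of $\Jac(X/B)$ is
homotopic to a unique algebraic one.
\end{Cor}
\par
\begin{Thm} \label{mcg}
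Let $g \geq 2$, $n \geq 0$ and $V = H^1(S_g,\QQ)$. For every subgroup $\Gamma$ of
finite index in the pure mapping class group $\Mod_{g,n}$ we have
$$ \dim H^1(\Gamma,V) = n \qquad \text{and} \qquad
H^1(\Gamma,\Sym^jV) = 0 \quad \text{for } j \geq 2. $$
\end{Thm}
\par
{\bf Proof:} Let $x_1,\ldots,x_n$ be the marked points. The differences between
$(2g-2)x_i$ and the canonical class define $n$ classes in $H^1(\Mod_{g,n},V)$. We show
that they restrict to a basis of $H^1(\Gamma,V)$. Restriction to a subgroup of finite
index is injective, so for both claims we may assume that $\Gamma$ acts trivially on
homology modulo $3$.
\par
In the projectivised Hodge bundle over the quotient of Teichm\"uller space by $\Gamma$
let $B_0$ be the set of forms with simple zeros distinct from the $x_i$. It is Zariski
open. Hence $\pi_1(B_0) \to \Gamma$ is onto, and the first cohomology of $\Gamma$
injects into that of $B_0$. Let $B$ be a component of the cover of $B_0$ that orders
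the simple zeros, and let $G$ be its Galois group. Then $B$ is a finite unramified
cover of the projectivised principal stratum with $n$ marked points. Thm.\ \ref{main}
gives the second claim and an injection $H^1(\Gamma,V) \to \cZ^G$.
\par
On a fixed curve the pairs consisting of a canonical divisor and one of its points form
a projective bundle over that curve, which is irreducible. So $G$ is transitive on the
$2g-2$ simple zeros. The $n$ classes above are therefore a basis of $\cZ^G$.
\hfill $\Box$

\section{Periodic points in a cylinder} \label{cylinder}

Let $(X^0,\omega^0)$ be a Veech surface, i.e.\ a surface with closed orbit. A point of
$X^0$ is {\em periodic} if it has a finite orbit under the affine diffeomorphisms. By
\cite{Mo06b} the difference of two such points is torsion in $A$. Inside a cylinder we
can say which torsion points occur.
\par
\begin{Thm} \label{cyl}
Suppose that $r>1$, and let $P_1$, $P_2$ be periodic points in the interior of the same
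cylinder of $(X^0,\omega^0)$. Then they lie on the same closed geodesic of this
cylinder, and their distance along it is a rational multiple of its length.
\end{Thm}
\par
{\bf Proof:} Using $\GL_2^+(\RR)$ we may assume that $\omega^0 = dx + i\,dy$ has
absolute periods in $K+iK$, and that the core curve has period $1$. For $\tau \in \HH$
let $X_\tau$ be the surface on which $dz = dx + \tau\,dy$ is holomorphic. For each
$\sigma$ there is a holomorphic form $\omega^\sigma_\tau$ on $X_\tau$ with class
$[dx]^\sigma + \phi_\sigma(\tau)[dy]^\sigma$. Here $\phi_\sigma$ maps $\HH$
holomorphically to the upper or the lower half plane. For $\sigma \neq {\rm id}$ it is
not a M\"obius transformation, since $\LL^\sigma$ is not maximal Higgs (\cite{Mo06a}).
\par
Join $P_1$ to $P_2$ by a segment $I$ inside the cylinder, with holonomy $(a,b)$. On the
holomorphic forms in $\WW_\CC$ integration over $I$ agrees with a unique element of
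$\WW_\RR^*$. This element depends continuously on $\tau$. It is rational by M\"oller's
theorem, hence constant. Therefore $a,b \in K$ and
$$ \int_I \omega^\sigma_\tau = \sigma(a) + \sigma(b)\,\phi_\sigma(\tau). $$
Let $\tau = iT$ with $T \to \infty$. On the cylinder
$\omega^\sigma_\tau = (1 + \sum_{j \neq 0} c_j e^{2\pi ijz})\,dz$, and the terms of this
series are orthogonal. The squared Hodge norm of $\omega^\sigma_\tau$ is proportional to
$|\Imag\phi_\sigma(iT)|$, which is $O(T)$ by the Schwarz lemma. In $X_\tau$ the segment
$I$ has length $O(T)$, and its distance from the boundary of the cylinder is proportional
to $T$. So the terms with $j \neq 0$ are exponentially small on $I$, and for some
$\varepsilon>0$
$$ \sigma(a) + \sigma(b)\,\phi_\sigma(iT) = a + b\,iT + O(e^{-\varepsilon T}). \eqno(4) $$
\par
Suppose that $b \neq 0$ and choose $\sigma \neq {\rm id}$. By $(4)$ the function
$\phi = \sigma(b)\phi_\sigma/b$ maps $\HH$ to itself, and $\Imag\phi(iT)/T \to 1$. The
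Herglotz representation shows that the harmonic function
$\Imag\phi(\tau) - \Imag\tau$ is non-negative. If it were positive, Harnack's inequality
would bound it from below at $iT$ by a positive multiple of $1/T$, contrary to $(4)$. So
it vanishes and $\phi_\sigma$ is a M\"obius transformation, a contradiction.
\newline
Hence $b=0$. Now $(4)$ gives $\sigma(a) = a$ for all $\sigma$, so $a$ is rational.
\hfill $\Box$

\begin{thebibliography}{EMM15}

\bibitem[Ap20]{Ap20} P.~Apisa, {\em $\GL_2\RR$-invariant measures in marked strata:
generic marked points, Earle-Kra for strata, and illumination}, Geom.\ Topol.\ 24 (2020).

\bibitem[Ar05]{Ar05} D.~Arapura, {\em The Leray spectral sequence is motivic},
Invent.\ Math.\ 160 (2005).

\bibitem[BCFN]{BCFN} D.~Bl\'azquez-Sanz, G.~Casale, J.~Freitag, J.~Nagloo,
{\em A differential approach to Ax-Schanuel, I}, arXiv:2102.03384.

\bibitem[CS08]{CS08} K.~Corlette, C.~Simpson, {\em On the classification of rank-two
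representations of quasiprojective fundamental groups}, Compos.\ Math.\ 144 (2008).

\bibitem[De71]{De71} P.~Deligne, {\em Th\'eorie de Hodge II}, Publ.\ Math.\ IH\'ES 40 (1971).

\bibitem[EMM15]{EMM15} A.~Eskin, M.~Mirzakhani, A.~Mohammadi, {\em Isolation,
equidistribution, and orbit closures for the $\SL(2,\RR)$ action on moduli space},
Ann.\ of Math.\ 182 (2015).

\bibitem[Fi16a]{Fi16a} S.~Filip, {\em Splitting mixed Hodge structures over affine
invariant manifolds}, Ann.\ of Math.\ 183 (2016).

\bibitem[Fi16b]{Fi16b} S.~Filip, {\em Semisimplicity and rigidity of the
Kontsevich-Zorich cocycle}, Invent.\ Math.\ 205 (2016).

\bibitem[Fi17]{Fi17} S.~Filip, {\em Zero Lyapunov exponents and monodromy of the
Kontsevich-Zorich cocycle}, Duke Math.\ J.\ 166 (2017).

\bibitem[Fo02]{Fo02} G.~Forni, {\em Deviation of ergodic averages for area-preserving
flows on surfaces of higher genus}, Ann.\ of Math.\ 155 (2002).

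\bibitem[GHS03]{GHS03} E.~Gutkin, P.~Hubert, T.~Schmidt, {\em Affine diffeomorphisms of
translation surfaces: periodic points, Fuchsian groups, and arithmeticity},
Ann.\ Sci.\ \'Ecole Norm.\ Sup.\ 36 (2003).

\bibitem[Ha95]{Ha95} R.~Hain, {\em Torelli groups and geometry of moduli spaces of curves},
in: Current topics in complex algebraic geometry, MSRI Publ.\ 28 (1995).

\bibitem[Ma76]{Ma76} H.~Masur, {\em The extension of the Weil-Petersson metric to the
boundary of Teichm\"uller space}, Duke Math.\ J.\ 43 (1976).

\bibitem[McC01]{McC01} J.~McCarthy, {\em On the first cohomology group of cofinite
subgroups in surface mapping class groups}, Topology 40 (2001).

\bibitem[Mo06a]{Mo06a} M.~M\"oller, {\em Variations of Hodge structures of a
Teichm\"uller curve}, J.\ Amer.\ Math.\ Soc.\ 19 (2006), 327--344.

\bibitem[Mo06b]{Mo06b} M.~M\"oller, {\em Periodic points on Veech surfaces and the
Mordell-Weil group over a Teichm\"uller curve}, Invent.\ Math.\ 165 (2006), 633--649.

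\bibitem[Mo08]{Mo08} M.~M\"oller, {\em Linear manifolds in the moduli space of one-forms},
Duke Math.\ J.\ 144 (2008).

\bibitem[Sa90]{Sa90} M.~Saito, {\em Mixed Hodge modules}, Publ.\ RIMS 26 (1990).

\bibitem[Wr14]{Wr14} A.~Wright, {\em The field of definition of affine invariant
submanifolds of the moduli space of abelian differentials}, Geom.\ Topol.\ 18 (2014).

\bibitem[Zu79]{Zu79} S.~Zucker, {\em Hodge theory with degenerating coefficients:
$L_2$ cohomology in the Poincar\'e metric}, Ann.\ of Math.\ 109 (1979).

\end{thebibliography}

\end{document}
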